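\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem}
\newtheorem*{corA}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\eps}{\varepsilon}
\newcommand{\Int}{\mathbb Z}
\newcommand{\Real}{\mathbb R}
\newcommand{\Comp}{\mathbb C}
\newcommand{\mdim}{\mathrm{mdim}}
\newcommand{\rc}{\mathrm{rc}}
\newcommand{\CX}{\mathrm{C}(X)\rtimes\Gamma}
\newcommand{\Meas}{\mathcal M_1(X,\Gamma)}

\begin{document}

\title[The radius of comparison of $\CX$]{The Phillips--Toms lower bound for $\CX$}
\author{Claude}
\date{Autonomous unpublished manuscript}

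\begin{abstract}
Let a countably infinite amenable group $\Gamma$ act on a compact metrizable space $X$, and suppose that the finite normal subgroups of $\Gamma$ act freely. It is shown that the radius of comparison of $\CX$ is at least $\frac12\mdim(X,\Gamma)$. No Rokhlin property is assumed, and the action need not be minimal or free. This proves the lower bound in the Phillips--Toms conjecture for all amenable groups. In particular, if $\CX$ is simple and $\mathcal Z$-stable, then $(X,\Gamma)$ has mean dimension zero.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a countably infinite amenable group acting freely and minimally on a compact metrizable space $X$. The crossed product $\CX$ satisfies every hypothesis of the classification theorem for nuclear C*-algebras, with one possible exception: it may fail to absorb the Jiang--Su algebra $\mathcal Z$. Giol and Kerr \cite{GK} found examples of this failure, all of positive mean dimension. Phillips and Toms conjectured that mean dimension measures the failure exactly, in the sense that
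\begin{equation}\label{PT}
\rc(\CX)=\tfrac12\mdim(X,\Gamma),
\end{equation}
where $\rc$ is the radius of comparison of \cite{Toms}.

For $\Gamma=\Int$, Elliott and Niu \cite{EN17} showed that mean dimension zero implies $\mathcal Z$-stability. Niu proved this implication \cite{Niu21}, and the inequality $\leq$ in \eqref{PT} \cite{Niu22}, for systems with the Uniform Rokhlin Property (URP) and Cuntz comparison of open sets (COS). These include all free minimal $\Int^d$-actions \cite{Niu24}. For finite-dimensional $X$, Glasner and Liu \cite{GL} obtained $\mathcal Z$-stability for every $\Gamma$.

The inequality $\geq$ says that mean dimension is always an obstruction to classifiability. Hirshberg and Phillips \cite{HP} bounded $\rc$ from below by a cohomological variant of mean dimension. The inequality itself was proved for minimal homeomorphisms in a recent preprint of OpenAI \cite{OAI}. Elliott and Niu extended it to free minimal actions with the (URP) in Theorem 1.2 of \cite{EN26}. (Corollary 1.4 there does not repeat the hypotheses of that theorem.) It is not known whether all free minimal actions of amenable groups have the (URP); see \cite{Nar} and \cite{Vac}.

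In this paper, the inequality is proved without it.

\begin{thmA}[Theorem \ref{main}]
Let a countably infinite amenable group $\Gamma$ act on a compact metrizable space $X$. If every finite normal subgroup of $\Gamma$ acts freely, then
$$\rc(\CX)\geq\tfrac12\mdim(X,\Gamma).$$
\end{thmA}

The hypothesis holds for all free actions, and for all actions whose crossed product is simple. It is vacuous when $\Gamma$ is torsion free. Thus the theorem applies to every homeomorphism, even one with periodic points or without the marker property. The constant $\frac12$ is optimal, by the upper bound of \cite{Niu22}. One obtains the converse of the main implication of \cite{Niu21}, with neither the (URP) nor (COS).

\begin{corA}[Corollary \ref{main-cor}]
Let $\Gamma$ be any countably infinite amenable group, and assume that $\CX$ is simple. If $\CX$ is $\mathcal Z$-stable, has finite nuclear dimension, or has strict comparison, then $\mdim(X,\Gamma)=0$. If $\mdim(X,\Gamma)=\infty$, then \eqref{PT} holds.
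\end{corA}

The inequality $\leq$ in \eqref{PT} is not proved here, and it remains open in general.

The idea is that Rokhlin towers always exist on the part of the system which carries the mean dimension. To estimate mean dimension, one cuts finitely many functions at a level chosen separately at each element of $\Gamma$. Only the places where a function is close to its level contribute. If the levels are chosen according to a random word, an orbit with many such places is correlated with that word. This correlation is detected by continuous functions of very small support, and these functions have few symmetries along the orbit (Section \ref{sec-words}). Any such family of functions produces Rokhlin towers, by a local improvement procedure which works for all invariant measures at once (Section \ref{sec-castles}). These two steps are the new ingredients.

Along the towers, comparison in $\CX$ lowers the dimension by a fixed factor (Section \ref{sec-gain}). This step adapts the method of \cite{OAI} and \cite{EN26}, and it relies on the torus compression theorem, quoted as Theorem \ref{compression}. Section \ref{sec-main} combines the steps. Section \ref{sec-urp} gives an application to the (URP).

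\section{Notation and preliminaries}

\subsection{Topological dynamical systems}

Throughout, $\Gamma$ is a countably infinite amenable group acting from the right on a nonempty compact metrizable space $X$. The letter $\mu$ ranges over the set $\Meas$ of invariant Borel probability measures. Write $[q]=\{1,\dots,q\}$.

A nonempty finite set $W\subseteq\Gamma$ is $(K,\delta)$-invariant if $\abs{WK\Delta W}<\delta\abs W$. This property passes to left translates. A statement holds for \emph{sufficiently invariant} $W$ if, for some finite $K\subseteq\Gamma$ and $\delta>0$, it holds for all $(K,\delta)$-invariant $W$. Since $\Gamma$ is infinite, sufficiently invariant sets are as large as one wishes.

\begin{lem}\label{usc}
\begin{enumerate}
\item If $Q_1\supseteq Q_2\supseteq\cdots$ are closed and $\mu(\bigcap_nQ_n)<\eps$ for all $\mu$, then there is $n$ such that $\mu(Q_n)<\eps$ for all $\mu$.
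\item If $Q$ is closed and $\mu(Q)<\eps$ for all $\mu$, then, for sufficiently invariant $W$, one has $\abs{\{v\in W:xv\in Q\}}<\eps\abs W$ for all $x\in X$.
\end{enumerate}
\end{lem}
\begin{proof}
The measure of a closed set is weak* upper semicontinuous. For (1), use the compactness of $\Meas$. For (2), use that limit points of the measures $\abs W^{-1}\sum_{v\in W}\delta_{xv}$ along a F{\o}lner sequence are invariant.
\end{proof}

\begin{defn}
A \emph{castle} is given by a finite family $\mathcal S$ of finite subsets of $\Gamma$ (the shapes) and closed sets $B_S\subseteq X$, $S\in\mathcal S$, such that the levels $B_Ss$, $s\in S\in\mathcal S$, are pairwise disjoint. The castle and the union of its levels are both denoted by $\Omega$. The system has the (URP) if there are castles with arbitrarily invariant shapes whose complements have arbitrarily small orbit capacity \cite{Niu22}.
\end{defn}

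Two tiling theorems are used. The first is from \cite{DHZ}. The second is from \cite{OW}; see also Theorem 4.36 of \cite{KL}.

\begin{thm}\label{tilings}
\begin{enumerate}
\item For every $(K,\delta)$, the group $\Gamma$ is a disjoint union of left translates of finitely many $(K,\delta)$-invariant sets.
\item For every $\eps>0$ there is $n_0$ with the following property. For every $(K,\delta)$ there are $(K,\delta)$-invariant sets $T_1,\dots,T_{n_0}$ containing $e$ such that every sufficiently invariant $W$ is covered, apart from at most $\eps\abs W$ points, by pairwise disjoint sets $P$, each satisfying
$$P\subseteq cT_i\subseteq W\quad\text{and}\quad\abs P\geq(1-\eps)\abs{T_i}$$
for some $c\in\Gamma$ and some $i$.
\end{enumerate}
\end{thm}

For a fixed tiling as in (1), the tiles contained in $W$ and the tiles meeting $W$ both have total size $(1+o(1))\abs W$ as $W$ becomes more invariant.

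\begin{defn}[see \cite{LW}]
The order of a finite open cover is the largest number of its members with a common point, minus one. Let $D(\mathcal U)$ be the least order of a finite open refinement of $\mathcal U$. Put $\mathcal U^W=\bigvee_{v\in W}\mathcal Uv^{-1}$ and
$$\mdim(\mathcal U)=\lim_W\frac{D(\mathcal U^W)}{\abs W},\qquad\mdim(X,\Gamma)=\sup_{\mathcal U}\mdim(\mathcal U),$$
where the limit is taken as $W$ becomes more invariant.
\end{defn}

\begin{lem}\label{pointwise}
Let $\mathcal W_1,\dots,\mathcal W_m$ be finite open covers of a compact metrizable space. If $\sum_i(\abs{\{V\in\mathcal W_i:x\in V\}}-1)\leq k$ at every point $x$, then $D(\bigvee_i\mathcal W_i)\leq k$.
\end{lem}
\begin{proof}
Subordinate partitions of unity map the space into a product of simplices. The image lies in the union of the faces of dimension at most $k$. On this polyhedron, the cover by products of open vertex stars has a refinement of order at most $k$. Its pullback refines $\bigvee_i\mathcal W_i$.
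\end{proof}

In particular, $D$ is subadditive under joins. It does not increase under pullbacks.

\begin{lem}\label{powers}
Suppose that for every sufficiently invariant $W$ there is $u\geq1$ such that the product cover $(\mathcal U^W)^{\times u}$ of $X^u$ satisfies $D((\mathcal U^W)^{\times u})\leq\rho u\abs W$. Then $\mdim(\mathcal U)\leq\rho$.
\end{lem}
\begin{proof}
Tile $\Gamma$ by translates of finitely many such sets $W_i$, with exponents $u_i$. Given a very invariant set $F$, group the tiles of shape $W_i$ inside $F$ into $u_i$-tuples, leaving fewer than $u_i$ of them over. For a tuple $c_1W_i,\dots,c_{u_i}W_i$, pull the product cover back by $x\mapsto(xc_1,\dots,xc_{u_i})$. Only $o(\abs F)$ points of $F$ lie in no tuple, so subadditivity gives $D(\mathcal U^F)\leq\rho\abs F+o(\abs F)$.
\end{proof}

\subsection{Crossed product C*-algebras}

The algebra $A=\CX$ is generated by $\mathrm C(X)$ and unitaries $u_\gamma$ with $u_\gamma fu_\gamma^*=f(\cdot\,\gamma)$. Each $x\in X$ gives a representation $\pi_x$ of $A$ on $\ell^2(\Gamma)$, defined by
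$$\pi_x(f)\delta_v=f(xv)\delta_v,\qquad\pi_x(u_\gamma)\delta_v=\delta_{v\gamma^{-1}}.$$
For a tracial state $\tau$ and a positive matrix $h$ over $A$, put $\mathrm d_\tau(h)=\lim_n(\tau\otimes\mathrm{Tr})(h^{1/n})$. If $h$ has entries in $\mathrm C(X)$, then $\mathrm d_\tau(h)=\int\mathrm{rank}\,h(x)\,d\mu$, where $\mu$ is the invariant measure induced by $\tau$.

\begin{defn}[\cite{Toms}]
A number $r\geq0$ is a \emph{comparison bound} for $A$ if $h_0$ is Cuntz subequivalent to $h_1$ whenever $h_0,h_1$ are positive matrices over $A$ with $\mathrm d_\tau(h_0)+r<\mathrm d_\tau(h_1)$ for all tracial states $\tau$. The radius of comparison $\rc(A)\in[0,\infty]$ is the infimum of the comparison bounds.
\end{defn}

\subsection{Torus compression}

The following is Theorem 1.3 of the companion preprint to \cite{OAI}, in the form stated in Section 3 of \cite{EN26}.

\begin{thm}\label{compression}
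Let $p\geq1$, $t=2p+1$, and $C=[-1,1]^t$. There are a smooth hypersurface $L\cong(\mathbb T^2)^p$ in the interior of $C$ and a complex vector bundle $\mathcal H\subseteq L\times\Comp^{2p}$ of rank $p$ with the following property.

Let $Y$ be compact metrizable, let $n\geq1$ and $0<a<\frac1{16}$, and let $f=(f_\nu):Y\to C^n$ be continuous. Let $\mathcal T$ be the space of pairs $(y,z)\in Y\times([-2,2]^t)^n$ such that $f(y)-z\in L^n$ and at most $an$ of the components $z_\nu$ are nonzero. Suppose that the bundle over $\mathcal T$ with fibres $\bigoplus_\nu\mathcal H_{f_\nu(y)-z_\nu}$ embeds in a trivial bundle of rank less than $2pn$. Then there are $u\geq1$ and a continuous map $G=(G_{i,\nu}):Y^u\to C^{un}$ such that, at every point $\mathbf y=(y_1,\dots,y_u)$,
\begin{enumerate}
\item $G_{i,\nu}(\mathbf y)=f_\nu(y_i)$ whenever $f_\nu(y_i)\in\partial C$, and
\item $G_{i,\nu}(\mathbf y)\in\partial C$ for at least $aun/8$ pairs $(i,\nu)$.
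\end{enumerate}
\end{thm}

\section{Castles from functions with small support}\label{sec-castles}

\begin{defn}
A finite family $\mathbf g=(g_1,\dots,g_d)$ of continuous real functions on $X$ is \emph{$\eta$-thin} if $\sum_i\mu(\{g_i\neq0\})\leq\eta$ for all $\mu$. The map $\pi(x)=(\mathbf g(xv))_{v\in\Gamma}$ is a factor map onto a subshift $Y\subseteq(\Real^d)^\Gamma$. The stabilizer of $\pi(x)$ is
$$H_x=\{\gamma\in\Gamma:\mathbf g(x\gamma v)=\mathbf g(xv)\text{ for all }v\in\Gamma\}.$$
\end{defn}

Note that $H_{xs}=s^{-1}H_xs$, and that $\{x:\gamma\in H_x\}$ is closed for each $\gamma$.

\begin{thm}\label{castles}
For every $(K,\delta)$ and $\eps>0$ there are a finite set $\Lambda\subseteq\Gamma$ containing $e$ and a number $\eta>0$ with the following property. Let $\mathbf g$ be $\eta$-thin, and put
$$M=\{x\in X:H_x\cap\Lambda\neq\{e\}\}.$$
If $Q\subseteq X$ is closed and $\mu(Q\cap M)<\eps$ for all $\mu$, then there is a castle $\Omega$ with $(K,\delta)$-invariant shapes such that
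$$\mu(Q\setminus\mathrm{int}\,\Omega)<6\eps,\quad\mu\in\Meas.$$
\end{thm}

It is essential that $\Lambda$ and $\eta$ do not depend on $\mathbf g$. The use of distinct levels below is in the spirit of the staggered boundaries of \cite{Nar}, and the sets $P_I$ come from Luby's random choice of independent sets \cite{Luby}.

\begin{proof}
Fix a tiling of $\Gamma$ by translates of a finite family $\mathcal S$ of $(K,\delta)$-invariant sets, each containing $e$. Put $\Sigma=\bigcup\mathcal S$. Choose a finite set $E$ so invariant that the tiles $cS$ contained in $E$ cover all but $\eps\abs E$ of its points, and that $E^+:=E\Sigma^{-1}\Sigma$ satisfies $\abs{E^+\setminus E}\leq\eps\abs E$. Let $F$ be a finite symmetric set with at least two elements which contains $\Sigma\cup E^+$. Put
$$\Lambda=F^4,\qquad N=\abs\Lambda,\qquad\eta=\frac{\eps}{12N^2}.$$
Let $\mathbf g$ and $Q$ be as in the statement. The construction takes place in $Y$, and $\mu(B)$ stands for $\mu(\pi^{-1}(B))$ when $B\subseteq Y$.

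\medskip\noindent\emph{Step 1: boxes.}
A \emph{box} is a finite intersection of sets $\{y:y_i(v)>\alpha\}$ or $\{y:y_i(v)<\alpha\}$. The numbers $\alpha$ are its \emph{levels}, and the sets $\{y:y_i(v)=\alpha\}$ are its \emph{walls}. Boxes form a base of $Y$. A finite cover of a compact set by boxes remains a cover after the boxes are shrunk slightly. One may therefore choose all boxes in this proof so that their levels are nonzero, pairwise distinct, and distinct from all levels used earlier.

At each stage, let $Z$ be the union of the walls of the boxes chosen so far. It is closed. A wall has measure $\mu(\{g_i=\alpha\})$, and for fixed $i$ the sets $\{g_i=\alpha\}$ are disjoint subsets of $\{g_i\neq0\}$. Hence, however many boxes have been chosen,
\begin{equation}\label{walls}
\mu(Z)\leq\eta,\quad\mu\in\Meas.
\end{equation}

\medskip\noindent\emph{Step 2: separated sets.}
Let $M_1\subseteq Y$ be the closed set of points fixed by some element of $F^2\setminus\{e\}$. Then $\pi^{-1}(M_1E)\subseteq M$. By Lemma \ref{usc}, there is an open set $M_2\supseteq M_1$ with $\mu(Q\cap\pi^{-1}(M_2E))<\eps$ for all $\mu$. Cover $Y\setminus M_2$ by boxes $U_1,\dots,U_m$ such that $U_i\gamma\cap U_i=\varnothing$ for $\gamma\in F^2\setminus\{e\}$. Put $U=\bigcup_iU_i$ and $R=\bigcap_{s\in E}Us$. Since $Y\setminus R\subseteq M_2E$, one has
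\begin{equation}\label{QR}
\mu(Q\setminus\pi^{-1}(R))<\eps,\quad\mu\in\Meas.
\end{equation}

The \emph{colour} of $y\in U$ is the least $i$ with $y\in U_i$. For $I\subseteq[m]$, let $P_I$ be the set of $y\in U$ such that $y$ has its colour in $I$, and no point $y\gamma$ with $\gamma\in F^2\setminus\{e\}$ has a colour in $I$. Then
\begin{equation}\label{separated}
P_I\gamma\cap P_I=\varnothing,\quad\gamma\in F^2\setminus\{e\}.
\end{equation}
Choose $I$ at random, including each colour independently with probability $1/N$. None of the points $y\gamma$ has the colour of $y$, so
\begin{equation}\label{luby}
\mathbb P(y\in P_I)\geq\frac1N\Big(1-\frac1N\Big)^{N-1}\geq\frac1{3N},\quad y\in U.
\end{equation}

\medskip\noindent\emph{Step 3: improving a packing.}
A \emph{packing} is a Borel map $\varphi:Y\to\mathcal S\cup\{\varnothing\}$ which is locally constant outside $ZF$, and such that for each $y$ the tiles $v\varphi(yv)$, $v\in\Gamma$, are pairwise disjoint. The sets $\varphi^{-1}(S)s$, $s\in S\in\mathcal S$, are then pairwise disjoint. Denote their union by $\Omega_\varphi$, and put
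$$P_\varphi=\{y:\abs{\{s\in E:ys\in R\setminus\Omega_\varphi\}}\geq3\eps\abs E\}.$$
By the definition of $R$, one has $P_\varphi\subseteq U$. By invariance of $\mu$,
\begin{equation}\label{poor}
\mu(R\setminus\Omega_\varphi)\leq3\eps+\mu(P_\varphi).
\end{equation}

Given $\varphi$ and $I$, define the \emph{$I$-move} as follows. The indicator of $P_\varphi\cap P_I$ is locally constant outside $ZF^3$. By \eqref{walls} and Lemma \ref{usc}, there is an open set $Z'\supseteq ZF^3$ with $\mu(Z')<2N\eta$ for all $\mu$. The set $(P_\varphi\cap P_I)\setminus Z'$ is compact and lies in the interior of $P_\varphi\cap P_I$. Cover it by finitely many new boxes contained in $P_\varphi\cap P_I$, and let $O$ be their union. Then
\begin{equation}\label{most}
\mu(P_\varphi\cap P_I)\leq\mu(O)+2N\eta.
\end{equation}

Now, for each $y$ and each $v$ with $yv\in O$, remove the tiles which meet $vE$, and insert $vcS$ for every tile $cS\subseteq E$ of the fixed tiling. By \eqref{separated}, the sets $vE^+$ involved are pairwise disjoint, so the resulting tiles are pairwise disjoint. The rule is equivariant, and so it defines a map $\varphi'$. The value $\varphi'(y)$ depends only on $\varphi(y)$ and on which points of $y\Sigma E^{-1}$ belong to $O$. Once the new walls are added to $Z$, the map $\varphi'$ is therefore locally constant outside $ZF$. Thus $\varphi'$ is a packing.

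The sets $\Omega_\varphi$ and $\Omega_{\varphi'}$ agree outside the disjoint union $\bigsqcup_{s\in E^+}Os$. For $y\in O$, the number of $s\in E^+$ for which $ys$ is an uncovered point of $R$ is at least $3\eps\abs E$ before the move, and at most $2\eps\abs E$ after it. Hence, for all $\mu$,
\begin{equation}\label{move}
\mu(R\setminus\Omega_{\varphi'})\leq\mu(R\setminus\Omega_\varphi)-\eps\mu(O)\quad\text{and}\quad\mu(P_\varphi\Delta P_{\varphi'})\leq N\mu(O).
\end{equation}

\medskip\noindent\emph{Step 4: iteration.}
A \emph{round} consists of one $I$-move for each $I\subseteq[m]$, in some order. Starting from the empty packing, perform $\lceil1/(\eps\eta)\rceil$ rounds, and call the result $\psi$. This construction does not depend on a measure.

Fix $\mu$. By \eqref{move}, the sum of $\mu(O)$ over all moves is at most $1/\eps$. So in some round this sum is at most $\eta$. Let $\varphi$ be the packing at the start of that round. By \eqref{most} and \eqref{move},
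$$\mu(P_\varphi\cap P_I)\leq N\eta+\eta+2N\eta\leq4N\eta,\quad I\subseteq[m].$$
Averaging over $I$ with \eqref{luby} gives $\mu(P_\varphi)\leq12N^2\eta=\eps$. By \eqref{poor} and the monotonicity in \eqref{move},
$$\mu(R\setminus\Omega_\psi)\leq\mu(R\setminus\Omega_\varphi)\leq4\eps.$$
This holds for every $\mu$.

The open sets $O_S=\pi^{-1}(\psi^{-1}(S)\setminus ZF)$ have pairwise disjoint translates $O_Ss$, $s\in S\in\mathcal S$. Since $\mu(ZF\Sigma)\leq N\eta\leq\eps$, it follows with \eqref{QR} that $\mu(Q\setminus\bigcup_SO_SS)<6\eps$ for all $\mu$. Exhaust each $O_S$ by the interiors of compact subsets, and apply Lemma \ref{usc}(1) to obtain closed bases.
\end{proof}

\section{Random words and castles}\label{sec-words}

Call functions $a_1,\dots,a_q$ on a right $\Gamma$-set \emph{$d$-bounded} if $0\leq a_b\leq1$ and $\sum_ba_b\leq d$. Their \emph{correlation} with a word $w\in[q]^T$, where $T\subseteq\Gamma$ is finite, is
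$$\psi(x)=\frac1{\abs T}\sum_{t\in T}a_{w(t)}(xt).$$
For a random word, a large correlation is rare, and it is incompatible with large stabilizers. The Cauchy--Schwarz estimate in the next proof is the Johnson bound of coding theory.

\begin{lem}\label{words}
Let $d\geq1$ and $0<\eps<1$. Let $q\geq d/\eps^2$ and $k\geq(q+1)/\eps$ be integers. For every finite $F\subseteq\Gamma$ and $\eta>0$, every sufficiently invariant set $T$ carries a word $w\in[q]^T$ with the following properties.
\begin{enumerate}
\item For any $d$-bounded Borel functions on $X$ and any $\mu$, one has $\mu(\{\psi>4\eps\})\leq\eta$.
\item For any $d$-bounded functions on any $\Gamma$-set, and any point $y$ of that set,
$$\psi(y)\leq4\eps+\frac1{\abs T}\abs{\{t\in T:\abs{\mathrm{Stab}(yt)\cap F}<k\}}.$$
\end{enumerate}
\end{lem}

\begin{proof}
One may assume that $e\in F$. Fix a finite set $S\subseteq\Gamma$ with
$$\abs S\geq\max\{2/(\eps^3\eta),\ 12\abs F^3q^2\}.$$
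Choose $w:\Gamma\to[q]$ with independent uniform values. The frequency of a given pattern among $(w(t\gamma))_{\gamma\in F^{-1}S}$, $t\in T$, has mean $q^{-\abs{F^{-1}S}}$ and variance at most $\abs{F^{-1}S}^2/\abs T$. So, for large $T$, one can fix $w$ such that
\begin{equation}\label{normal}
\text{every pattern on $F^{-1}S$ has frequency at most }2q^{-\abs{F^{-1}S}}.
\end{equation}
Assume also that $\abs{Ts\setminus T}\leq\eps\abs T$ for $s\in S$, and that $\abs{TF\setminus T}\leq\abs T/(2\abs F)$. The required word is the restriction of $w$ to $T$.

Put $\psi_t(x)=\abs S^{-1}\sum_{s\in S}a_{w(ts)}(xs)$. Say that $t\in T$ is \emph{high} for $x$ if $\psi_t(xt)>2\eps$. The average of $\psi_t(xt)$ over $t\in T$ is within $\eps$ of $\psi(x)$. Hence
\begin{equation}\label{high}
\psi(x)\leq3\eps+\frac1{\abs T}\abs{\{t\in T:t\text{ is high for }x\}}.
\end{equation}

(1) Fix $x$. For a uniformly random $\omega\in[q]^S$, the average $\abs S^{-1}\sum_sa_{\omega(s)}(xs)$ has mean at most $d/q\leq\eps$ and variance at most $1/\abs S$. By Chebyshev's inequality and \eqref{normal}, the proportion of $t\in T$ with $\psi_t(x)>2\eps$ is at most $2/(\eps^2\abs S)$. Since $\mu$ is invariant, the last term of \eqref{high} has integral at most $2/(\eps^2\abs S)\leq\eps\eta$. Markov's inequality gives (1).

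(2) Call $v\in T$ \emph{typical} if, for all distinct $t,t'\in vF^{-1}$, the equality $w(ts)=w(t's)$ holds for at most $2\abs S/q$ elements $s\in S$. For a random pattern, each of these equalities has probability $1/q$, and it shares a variable with at most two of the others. The number of equalities thus has variance at most $3\abs S$. By Chebyshev's inequality and \eqref{normal}, the proportion of points of $T$ which are not typical is at most $6\abs F^2q^2/\abs S\leq1/(2\abs F)$. So all but $\abs T/\abs F$ points of $TF$ are typical points of $T$.

Count the pairs $(t,v)$ such that $t$ is high for $y$, $v\in tF$, and $yv=yt$. At most $\abs T$ pairs have a second entry which is not a typical point of $T$. Let $v$ be typical, and let $t_1,\dots,t_m$ be paired with it. Put $n_b(s)=\abs{\{i:w(t_is)=b\}}$. Since $yt_i=yv$, the Cauchy--Schwarz inequality gives
$$(2\eps m)^2\leq\Big(\frac1{\abs S}\sum_{s,b}n_b(s)a_b(yvs)\Big)^2\leq\frac d{\abs S}\sum_{s,b}n_b(s)^2\leq d\Big(m+\frac{2m^2}q\Big)\leq dm+2\eps^2m^2.$$
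Hence $m\leq q$, and there are at most $(q+1)\abs T$ pairs in all. A high $t$ with $\abs{\mathrm{Stab}(yt)\cap F}\geq k$ occurs in at least $k$ pairs. There are thus at most $\eps\abs T$ such $t$, and (2) follows from \eqref{high}.
\end{proof}

The next proposition replaces the (URP).

\begin{prop}\label{hits}
Assume that every finite normal subgroup of $\Gamma$ acts freely on $X$. For all $d\geq1$ and $\eps'>0$ there is a finite alphabet $\mathcal A$ with the following property.

Let $A_b$, $b\in\mathcal A$, be closed subsets of $X$ such that no point lies in more than $d$ of them. Then, for every $(K,\delta)$, there is a castle $\Omega$ with $(K,\delta)$-invariant shapes such that every sufficiently invariant set $W$ carries a word $z\in\mathcal A^W$ with
$$\abs{\{v\in W:xv\in A_{z(v)}\setminus\Omega\}}\leq\eps'\abs W,\quad x\in X.$$
\end{prop}

\begin{proof}
Assume that $\eps'<1$ and put $\eps=\eps'/22$. Choose $q$ and $k$ as in Lemma \ref{words}, and let $n_0$ be given by Theorem \ref{tilings}(2) for $\eps/2$. Put $J=\lceil\eps^{-2}\rceil$ and $\mathcal A=[q]^J$.

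Let the sets $A_b$ and the pair $(K,\delta)$ be given. For each $j\in[J]$, no point lies in more than $d$ of the closed sets $\bigcup\{A_b:b_j=l\}$, $l\in[q]$. The same is true for small neighbourhoods of these sets. So there are $d$-bounded continuous functions $a^j_1,\dots,a^j_q$ such that
\begin{equation}\label{one}
a^j_{b_j}=1\text{ on }A_b,\quad b\in\mathcal A.
\end{equation}
Let $\Lambda$ and $\eta$ be given by Theorem \ref{castles} for $(K,\delta)$ and $\eps$.

\medskip\noindent\emph{Step 1: a thin family.}
Let $N$ be the normal subgroup generated by those elements of $\Lambda$ which have finite order and a finite conjugacy class. It is finite by Dicman's lemma (14.5.7 of \cite{Rob}), and so it acts freely. By compactness, there is a continuous map $\xi=(\xi_1,\dots,\xi_n):X\to\Real^n$ with $\xi(x\gamma)\neq\xi(x)$ for all $x\in X$ and $\gamma\in N\setminus\{e\}$.

Fix an integer $m>k\abs\Lambda/\eps$. Choose a finite set $F_1\subseteq\Gamma$ with $\abs{F_1}\geq k$ which satisfies the following for each $\gamma\in\Lambda\setminus N$.
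\begin{itemize}
\item If $\gamma$ has infinite order, then $\gamma,\gamma^2,\dots,\gamma^k\in F_1$.
\item If $\gamma$ has finite order, then it has infinitely many conjugates. Fix $s_1,\dots,s_m$ such that the elements $s_i\gamma s_i^{-1}$ are distinct, and require that $s_l^{-1}s_i\gamma s_i^{-1}s_l\in F_1$ for all $i,l$.
\end{itemize}
For $j=1,\dots,J$ in turn, choose $T_{j,1},\dots,T_{j,n_0}$ by Theorem \ref{tilings}(2), so invariant that Lemma \ref{words} applies to them with $F_j$ and $\eta/((n+1)Jn_0)$. Let $w_{j,i}$ be the resulting words, and let $\psi_{j,i}$ be the correlation of $a^j_1,\dots,a^j_q$ with $w_{j,i}$. Then let $F_{j+1}$ be the union of the sets $s^{-1}F_js$, $s\in\bigcup_iT_{j,i}^{-1}T_{j,i}$.

Let $\mathbf g$ consist of the functions
$$g_{j,i}=(\psi_{j,i}-4\eps)_+\quad\text{and}\quad g_{j,i}\xi_l,\qquad j\in[J],\ i\in[n_0],\ l\in[n].$$
It is $\eta$-thin by Lemma \ref{words}(1). Use $\pi$, $Y$, $H_x$ and $M$ as in Section \ref{sec-castles}, and consider the closed sets
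$$E_j=\{x\in X:\abs{H_x\cap F_j}\geq k\},\quad j\in[J+1].$$
They satisfy $E_j\subseteq E_jT_{j,i}^{-1}T_{j,i}\subseteq E_{j+1}$.

\medskip\noindent\emph{Step 2: few symmetries outside $E_1$.}
Let us show that
\begin{equation}\label{mirrors}
\mu(M\setminus E_1)<\eps,\quad\mu\in\Meas.
\end{equation}
Fix $\gamma\in\Lambda\setminus\{e\}$, and put $M_\gamma=\{x:\gamma\in H_x\}$. If $\gamma$ has infinite order, then $M_\gamma\subseteq E_1$.

Suppose that $\gamma\in N$, and let $x\in M_\gamma$. If some $g_{j,i}(xv)$ were nonzero, one would have $\xi(xv)=\xi(x\gamma v)=\xi(xv\cdot v^{-1}\gamma v)$, contrary to the choice of $\xi$. So $\mathbf g$ vanishes on the orbit of $x$, and $H_x=\Gamma$. Again $M_\gamma\subseteq E_1$.

In the remaining case, $xs_i\in M_\gamma$ means that $s_i\gamma s_i^{-1}\in H_x$. If this happens for $k$ indices $i$, then every $xs_l$ lies in $E_1$. So fewer than $k$ of the points $xs_1,\dots,xs_m$ lie in $M_\gamma\setminus E_1$, and $\mu(M_\gamma\setminus E_1)\leq k/m$. Summing over $\gamma$ proves \eqref{mirrors}.

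\medskip\noindent\emph{Step 3: a null set.}
For $E\subseteq X$, put
$$G_{j,i}(E)=\{x:\psi_{j,i}(x)\geq6\eps\text{ and }\abs{\{t\in T_{j,i}:xt\notin E\}}\leq\eps\abs{T_{j,i}}\}.$$
The set $G=G_{j,i}(E_j)$ is null for every $\mu$. To see this, write the conditional expectations of the functions $a^j_l$ with respect to $\pi$ as $\bar a_l\circ\pi$, where the $\bar a_l$ are $d$-bounded Borel functions on $Y$. The conditional expectation of $\psi_{j,i}$ is then $\bar\psi\circ\pi$, where $\bar\psi$ is the correlation of the $\bar a_l$ with $w_{j,i}$. Lemma \ref{words}(2), applied to $Y$, gives $\bar\psi\circ\pi\leq5\eps$ on $G$. Since $g_{j,i}$ belongs to $\mathbf g$, the set $G$ is the preimage of a closed subset of $Y$. Therefore
$$6\eps\mu(G)\leq\int_G\psi_{j,i}\,d\mu=\int_G\bar\psi\circ\pi\,d\mu\leq5\eps\mu(G),$$
and $\mu(G)=0$.

As closed neighbourhoods $E$ decrease to $E_j$, the closed sets $G_{j,i}(E)$ decrease to $G$. Put $E'_{J+1}=X$. Using Lemma \ref{usc}(1), choose open sets $E'_j\supseteq E_j$, for $j=J,\dots,1$ in turn, such that
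\begin{equation}\label{nbhd}
E'_jT_{j,i}^{-1}T_{j,i}\subseteq E'_{j+1}\quad\text{and}\quad\mu(G_{j,i}(\overline{E'_j}))<\frac{\eps}{n_0\abs{T_{j,i}}}
\end{equation}
for all $i$ and $\mu$.

By \eqref{mirrors}, Theorem \ref{castles} applies with $Q=X\setminus E'_1$. Let $\Omega$ be the resulting castle. By Lemma \ref{usc}(2), for sufficiently invariant $W$,
\begin{equation}\label{outside}
\abs{\{v\in W:xv\notin E'_1\cup\Omega\}}\leq6\eps\abs W,\quad x\in X.
\end{equation}

\medskip\noindent\emph{Step 4: the word.}
Let $W$ be sufficiently invariant. For each $j$, cover all but $\eps\abs W$ points of $W$ by disjoint pieces $P\subseteq cT_{j,i}\subseteq W$ with $\abs P\geq(1-\eps/2)\abs{T_{j,i}}$. Define the $j$th component of $z$ by $z_j(ct)=w_{j,i}(t)$ for $ct\in P$, and arbitrarily outside the pieces.

Fix $x\in X$, and call $v\in W$ \emph{bad} if $xv\in A_{z(v)}\cap E'_1$. The sets $E'_j$ increase, so there is $j\in[J]$ with
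\begin{equation}\label{pigeon}
\abs{\{v\in W:xv\in E'_{j+1}\setminus E'_j\}}\leq\eps^2\abs W.
\end{equation}
Consider the pieces for this $j$. At most $\eps\abs W$ bad points lie outside them. The pieces $P\subseteq cT_{j,i}$ which contain a bad point are of three kinds.
\begin{enumerate}
\item Pieces with $\psi_{j,i}(xc)<6\eps$. By \eqref{one}, such a piece has at most $6\eps\abs{T_{j,i}}\leq12\eps\abs P$ bad points. Together they contribute at most $12\eps\abs W$.
\item Pieces with $xc\in G_{j,i}(\overline{E'_j})$. By \eqref{nbhd} and Lemma \ref{usc}(2), they have total size at most $\eps\abs W$.
\item The other pieces. Here $xct\notin E'_j$ for more than $\eps\abs{T_{j,i}}$ elements $t\in T_{j,i}$. Since $P$ contains a bad point, \eqref{nbhd} gives $xcT_{j,i}\subseteq E'_{j+1}$. So at least $\eps\abs P/2$ points of $P$ are counted in \eqref{pigeon}, and these pieces have total size at most $2\eps\abs W$.
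\end{enumerate}
There are thus at most $16\eps\abs W$ bad points. With \eqref{outside}, this gives the bound $22\eps\abs W=\eps'\abs W$.
\end{proof}

\section{Comparison and the mean dimension along a castle}\label{sec-gain}

For a finite open cover $\mathcal V$ and a closed set $\Omega$, put $\mathcal V_\Omega=\mathcal V\cup\{X\setminus\Omega\}$. This cover resolves an orbit only at its visits to $\Omega$. The grouping of colours and the bundle embedding in the next proof are adapted from \cite{OAI} and \cite{EN26}. The difference is that the castle need not cover most of $X$.

\begin{prop}\label{gain}
Let $r$ be a comparison bound for $\CX$, and let $\rho_0>2r$. There is $\kappa\in(0,1)$ with the following property. If $\rho\geq\rho_0$ and $\mathcal V$ is a finite open cover with $\mdim(\mathcal V)<\rho$, then
$$\mdim(\mathcal V_\Omega)<(1-\kappa)\rho$$
for every castle $\Omega$ with sufficiently invariant shapes.
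\end{prop}

\begin{proof}
Choose $p\geq1$ and $\beta\in(0,1)$ such that $r<(1-\beta)p\theta_0$, where $t=2p+1$ and $\theta_0=\rho_0/(t+1)$. Choose $a\in(0,\frac1{16})$ with
\begin{equation}\label{choice-a}
(1+a)^2(2-\beta)+2a(3+1/\theta_0)<2,
\end{equation}
and put $\kappa=a/(40(t+1))$. Given $\rho$ and $\mathcal V$, put
$$\theta=\frac\rho{t+1},\qquad\lambda=(2-\beta)p\theta,$$
so that $p\theta+r<\lambda$. Let $C$, $L$ and $\mathcal H$ be as in Theorem \ref{compression}. Identify $C$ with the $t$-simplex by a homeomorphism. A point $y\in C$ then has barycentric coordinates $y^0,\dots,y^t$, and $y\in\partial C$ exactly when one of them is zero. Fix a point $*\in\partial C$.

\medskip\noindent\emph{Step 1: slots.}
Tile $\Gamma$ by translates of finitely many large finite sets. To one point of each tile $P$, attach a number of \emph{slots} between $(1+\kappa)\theta\abs P$ and $(1+2\kappa)\theta\abs P$. Let $\mathcal N(F)$ be the set of slots attached to points of $F$. For sufficiently invariant $F$,
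\begin{equation}\label{slots}
\theta\abs F\leq\abs{\mathcal N(F)}\leq(1+3\kappa)\theta\abs F.
\end{equation}

Let $\Omega$ have bases $B_S$, $S\in\mathcal S$. Put $\Sigma=\bigcup\mathcal S$ and $m_S=\lfloor\theta\abs S\rfloor$. Assume that the shapes are so invariant that \eqref{slots} holds for all their left translates, and that
$$\lambda\abs S\geq1/a,\qquad D(\mathcal V^S)+1\leq(t+1)m_S,\qquad S\in\mathcal S.$$
Fix injections $\iota_{c,S}:[m_S]\to\mathcal N(cS)$ for $c\in\Gamma$ and $S\in\mathcal S$. Choose open sets $O_S\supseteq B_S$ whose translates $O_Ss$, $s\in S\in\mathcal S$, are still pairwise disjoint. Say that $(c,S)$ is \emph{active} at $x$ if $xc\in O_S$. Distinct pairs which are active at the same point have disjoint sets $cS$, and hence use disjoint sets of slots.

By barycentric subdivision of a nerve, $\mathcal V^S$ has a finite open refinement consisting of families $\mathcal C_{S,l,j}$, $l\in[m_S]$, $0\leq j\leq t$, each of which is pairwise disjoint. Let $V_{S,l,j}$ be the union of $\mathcal C_{S,l,j}$. Cover $B_S$ by open sets $X_{S,l}$ with $\overline{X_{S,l}}\subseteq O_S\cap\bigcup_jV_{S,l,j}$. Using a partition of unity on $\overline{X_{S,l}}$ and the Tietze theorem, choose continuous maps $f_{S,l}:X\to C$ such that
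\begin{equation}\label{subordinate}
x\in X_{S,l}\text{ and }f_{S,l}(x)^j>0\quad\Longrightarrow\quad x\in V_{S,l,j},
\end{equation}
and such that $f_{S,l}=*$ outside a compact set $B'_S\subseteq O_S$. Put $\Omega'=\bigcup_SB'_SS$.

For a finite set $W$, put $n=\abs{\mathcal N(W)}$ and define $f=(f_\nu)_{\nu\in\mathcal N(W)}:X\to C^n$ by
$$f_\nu(x)=\begin{cases}f_{S,l}(xc),&\text{if $\nu=\iota_{c,S}(l)$ with $cS\subseteq W$ and $(c,S)$ active at $x$,}\\ *,&\text{otherwise.}\end{cases}$$
This map is well defined and continuous.

\medskip\noindent\emph{Step 2: a comparison.}
Using a tubular neighbourhood of $L$, choose a continuous map $\Pi:C\to\mathrm M_{2p}(\Comp)^+$ of rank at most $p$, which vanishes on $\partial C$, is projection valued near $L$, and has range $\mathcal H_y$ at $y\in L$. Put
$$h_0=\bigoplus_{S,l}\Pi\circ f_{S,l}.$$
Let $h_1$ be a positive diagonal matrix over $\mathrm C(X)$ having $\lceil\lambda\rceil$ entries with open support $X\setminus\Omega'$, and $\lceil\lambda\abs S\rceil$ entries with open support $O_S$ for each $S$. If a tracial state $\tau$ induces $\mu$, then
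$$\mathrm d_\tau(h_0)\leq p\sum_Sm_S\mu(O_S)\leq p\theta,\qquad\mathrm d_\tau(h_1)\geq\lambda\Big(\mu(X\setminus\Omega')+\sum_S\abs S\mu(O_S)\Big)\geq\lambda.$$
Since $r$ is a comparison bound, there is a rectangular matrix $R$ over the algebraic crossed product with
\begin{equation}\label{witness}
\Vert R^*h_1R-h_0\Vert<\tfrac12.
\end{equation}
There is a finite set $K\ni e$ such that $\pi_x(R)$ takes vectors supported in $F$ to vectors supported in $FK$, for all $x$ and $F$. Put $W^+=W\cup W\Sigma^{-1}K$. From now on, let $W$ be so invariant that it satisfies \eqref{slots} and
$$\abs{W^+\setminus W}\leq a\abs W,\qquad\abs{W^+\Sigma}\leq(1+a)\abs W.$$

\medskip\noindent\emph{Step 3: a bundle embedding.}
Choose a continuous function $\chi:[-2,2]^t\to[0,1]$ with $\chi(0)=1$. Take its support so small that, whenever $y\in L$ and $\chi(z)>0$, the matrix $\Pi(y+z)$ is a projection which is injective on $\mathcal H_y$.

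Let $\mathcal T$ be the space associated with $f$ in Theorem \ref{compression}. For $(x,z)\in\mathcal T$ and $\zeta=(\zeta_\nu)\in\bigoplus_\nu\mathcal H_{f_\nu(x)-z_\nu}$, define a vector $\xi$ in the space of $\pi_x(h_0)$ by
$$\xi(c,S,l)=\chi(z_\nu)\,\Pi(f_{S,l}(xc))\,\zeta_\nu,\qquad\nu=\iota_{c,S}(l),$$
if $cS\subseteq W$, and by $\xi(c,S,l)=0$ otherwise. Only active pairs contribute, and $\pi_x(h_0)\xi=\xi$. Put
$$\Phi_{x,z}(\zeta)=\Big(\pi_x(h_1^{1/2}R)\xi,\ \big((1-\chi(z_\nu))\zeta_\nu\big)_\nu\Big).$$
This linear map depends continuously on $(x,z)$. Its first component is supported in $W^+$, so it takes values in a fixed finite-dimensional coordinate space.

The map $\Phi_{x,z}$ is injective. Indeed, if the first component vanishes, then $\xi=0$ by \eqref{witness}. If $\chi(z_\nu)>0$, then $f_\nu(x)\neq*$, so $\nu$ is used by an active pair, and $\xi=0$ forces $\zeta_\nu=0$. The second component detects the remaining $\zeta_\nu$.

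Let us count the nonzero coordinates of $\Phi_{x,z}(\zeta)$. The second component has at most $2pan$ of them. The entries of $h_1$ with supports $O_S$ contribute at most
$$\sum_{c\in W^+,\ (c,S)\text{ active}}\lceil\lambda\abs S\rceil\leq(1+a)\lambda\abs{W^+\Sigma}\leq(1+a)^2\lambda\abs W.$$
For the other entries, note that $f_\nu(x)\in L$ for at least $(1-a)n$ slots. Each of these is used by a pair with $cS\subseteq W$ and $xc\in B'_S$, and such a pair uses at most $\theta\abs S$ slots. Thus $xv\in\Omega'$ for at least $(1-a)n/\theta\geq(1-a)\abs W$ points $v\in W$. The entries with support $X\setminus\Omega'$ therefore contribute at most
$$2a\lceil\lambda\rceil\abs W\leq2a(2+1/\theta_0)p\theta\abs W.$$
Since $\theta\abs W\leq n$, it follows from \eqref{choice-a} that $\Phi_{x,z}(\zeta)$ has at most $2pn-1$ nonzero coordinates.

Compose $\Phi$ with a fixed Vandermonde matrix with $2pn-1$ rows, any $2pn-1$ or fewer of whose columns are independent. The result is a bundle embedding in a trivial bundle of rank $2pn-1$. Theorem \ref{compression} now provides $u$ and $G:X^u\to C^{un}$.

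\medskip\noindent\emph{Step 4: a cover of smaller order.}
For each $i\in[u]$ and each $(c,S)$ with $cS\subseteq W$, let $\mathcal W_{i,c,S}$ consist of the set $\{\mathbf x\in X^u:x_ic\notin B_S\}$ and the sets
$$\{\mathbf x\in X^u:x_ic\in V\cap X_{S,l},\ G_{i,\iota_{c,S}(l)}(\mathbf x)^j>0\},$$
where $l\in[m_S]$, $0\leq j\leq t$, and $V\in\mathcal C_{S,l,j}$.

This is an open cover of $X^u$. Indeed, suppose that $x_ic\in X_{S,l}$, put $\nu=\iota_{c,S}(l)$, and choose $j$ with $G_{i,\nu}(\mathbf x)^j>0$. Then $f_\nu(x_i)^j>0$ by Theorem \ref{compression}(1), and so $x_ic\in V_{S,l,j}$ by \eqref{subordinate}.

If $(c,S)$ is not active at $x_i$, then $\mathbf x$ lies in exactly one member of $\mathcal W_{i,c,S}$. Otherwise, the number of members containing $\mathbf x$, minus one, is at most the total number of nonzero barycentric coordinates of the points $G_{i,\iota_{c,S}(l)}(\mathbf x)$, $l\in[m_S]$. Active pairs use disjoint sets of slots. By Theorem \ref{compression}(2), Lemma \ref{pointwise} and \eqref{slots},
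$$D\Big(\bigvee_{i,c,S}\mathcal W_{i,c,S}\Big)\leq\Big(t+1-\frac a8\Big)un\leq(1-5\kappa)(1+3\kappa)\rho u\abs W\leq(1-2\kappa)\rho u\abs W.$$

Put $W^\circ=\{v\in W:v\Sigma^{-1}\Sigma\subseteq W\}$. The join above refines $((\mathcal V_\Omega)^{W^\circ})^{\times u}$. To check this, fix one of its members, an index $i$, and $v\in W^\circ$. If the member uses the set $\{x_ic\notin B_S\}$ for every $(c,S)$ with $v\in cS$, then $x_iv\notin\Omega$ throughout it. Otherwise $x_ic$ stays in one member of $\mathcal V^S$ for some such pair, and so $x_iv$ stays in one member of $\mathcal V$.

The points of $W\setminus W^\circ$ add at most $u\abs{W\setminus W^\circ}D(\mathcal V_\Omega)$ to the estimate. For sufficiently invariant $W$, one therefore has
$$D\big(((\mathcal V_\Omega)^W)^{\times u}\big)\leq(1-\tfrac32\kappa)\rho u\abs W.$$
Lemma \ref{powers} completes the proof.
\end{proof}

\section{The radius of comparison of $\CX$}\label{sec-main}

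\begin{thm}\label{main}
Let a countably infinite amenable group $\Gamma$ act on a compact metrizable space $X$. If every finite normal subgroup of $\Gamma$ acts freely, then
$$\rc(\CX)\geq\tfrac12\mdim(X,\Gamma).$$
\end{thm}

\begin{proof}
Let $r$ be a comparison bound; if there is none, there is nothing to prove. Let $\rho_0>2r$ and $\eps>0$, and let $\mathcal U=\{U_1,\dots,U_d\}$ be an open cover of $X$. It is enough to show that
\begin{equation}\label{goal}
\mdim(\mathcal U)\leq\rho_0+d\eps.
\end{equation}
Let $f=(f_1,\dots,f_d):X\to[0,1]^d$ be a partition of unity subordinate to $\mathcal U$. Take $\kappa$ from Proposition \ref{gain}, and choose $J\geq1$ with $(1-\kappa)^J(d+1)\leq\rho_0$. Let $\mathcal A$ be the alphabet of Proposition \ref{hits} for $d$ and $\eps/J$.

Choose levels $\theta_b$, $b\in\mathcal A^J$, and $\sigma>0$ such that the intervals $[\theta_b-2\sigma,\theta_b+2\sigma]$ are pairwise disjoint and contained in $(0,1/d)$. Put
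$$A_b=\{x:\abs{f_i(x)-\theta_b}\leq\sigma\text{ for some }i\}.$$
No point lies in more than $d$ of these sets. Let $\mathcal V_0$ be the pullback under $f$ of a finite open cover of $[0,1]^d$ which has order at most $d$ and consists of sets of diameter less than $\sigma/2$. Then $\mdim(\mathcal V_0)\leq d$, however small $\sigma$ is.

For $j=1,\dots,J$ in turn, apply Proposition \ref{hits} to the sets $\bigcup\{A_b:b_j=l\}$, $l\in\mathcal A$. Take the shapes of the resulting castle $\Omega_j$ so invariant that Proposition \ref{gain} applies to $\mathcal V_{j-1}$, and put $\mathcal V_j=(\mathcal V_{j-1})_{\Omega_j}$. By induction,
$$\mdim(\mathcal V_j)<\max\{\rho_0,(1-\kappa)^j(d+1)\}.$$
In particular, $\mdim(\mathcal V_J)<\rho_0$.

Put $Q=\bigcap_j\Omega_j$, and let $W$ be sufficiently invariant. Then $k:=D((\mathcal V_J)^W)\leq\rho_0\abs W$. The $J$ words provided by Proposition \ref{hits} combine into a word $z\in(\mathcal A^J)^W$ with
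\begin{equation}\label{few}
\abs{\{v\in W:xv\in A_{z(v)}\setminus Q\}}\leq\eps\abs W,\quad x\in X.
\end{equation}

Let $\mathcal O$ be a refinement of $(\mathcal V_J)^W$ of order $k$, with a subordinate partition of unity $(\lambda_O)_{O\in\mathcal O}$ and chosen points $x_O\in O$. For $v\in W$ and $i\in[d]$, choose numbers $\alpha_{O,v,i}$ within $\sigma/2$ of $f_i(x_Ov)$, in general position, so that every square minor of the matrix $(\alpha_{O,v,i}-\theta_{z(v)})_{(v,i),O}$ is nonzero. Put
$$\phi_{v,i}=\sum_{O\in\mathcal O}\alpha_{O,v,i}\lambda_O.$$
At most $k+1$ of the $\lambda_O$ are nonzero at a given point $x$. By the choice of the minors, $\phi_{v,i}(x)=\theta_{z(v)}$ holds for at most $k$ pairs $(v,i)$.

If $xv\in Q$ and $x\in O\in\mathcal O$, then any member of $\mathcal V_J$ containing $Ov$ belongs to $\mathcal V_0$. Hence $\abs{\phi_{v,i}(x)-f_i(xv)}\leq\sigma$ whenever $xv\in Q$. Define $F_{v,i}(x)$ to be the point of $[f_i(xv)-\sigma,f_i(xv)+\sigma]$ nearest to $\phi_{v,i}(x)$. This function is continuous, and it agrees with $\phi_{v,i}$ when $xv\in Q$. Moreover, $F_{v,i}(x)=\theta_{z(v)}$ implies that $xv\in A_{z(v)}$. By \eqref{few}, at each $x$ this equality holds for at most
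$$k':=k+d\eps\abs W$$
pairs $(v,i)$. By compactness, there is $\sigma'\in(0,\sigma)$ such that, at each $x$, at most $k'$ pairs satisfy $\abs{F_{v,i}(x)-\theta_{z(v)}}\leq\sigma'$.

Let $\mathcal W_{v,i}$ be the cover by the two sets $\{F_{v,i}>\theta_{z(v)}-\sigma'\}$ and $\{F_{v,i}<\theta_{z(v)}+\sigma'\}$. By Lemma \ref{pointwise}, $D(\bigvee_{v,i}\mathcal W_{v,i})\leq k'$.

This join refines $\mathcal U^W$. Indeed, take a point $x$ in one of its members. For each $v\in W$ there is $i$ with $f_i(xv)\geq1/d$, and so $F_{v,i}(x)>\theta_{z(v)}+\sigma$. The member must therefore use the first set of $\mathcal W_{v,i}$. Every point $x'$ of that set satisfies $f_i(x'v)>\theta_{z(v)}-2\sigma>0$, and hence $x'v\in U_i$.

Thus $D(\mathcal U^W)\leq k'\leq(\rho_0+d\eps)\abs W$, which proves \eqref{goal}.
\end{proof}

\begin{cor}\label{main-cor}
Let $\Gamma$ be a countably infinite amenable group, and assume that $A=\CX$ is simple. Then $\rc(A)\geq\frac12\mdim(X,\Gamma)$, with equality if $\mdim(X,\Gamma)=\infty$. If $A$ is $\mathcal Z$-stable, has finite nuclear dimension, or has strict comparison, then $\mdim(X,\Gamma)=0$.
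\end{cor}
\begin{proof}
The action is minimal and topologically free \cite{AS}. For a finite normal subgroup $N$, the points fixed by some element of $N\setminus\{e\}$ form a closed, invariant, nowhere dense set. This set is empty by minimality, so Theorem \ref{main} applies. Finite nuclear dimension implies $\mathcal Z$-stability \cite{Win}, which implies strict comparison \cite{Ror}, and this gives $\rc(A)=0$.
\end{proof}

\section{An application to the Uniform Rokhlin Property}\label{sec-urp}

Taking $Q=X$ in Theorem \ref{castles} gives a criterion for the (URP) which involves one group element at a time.

\begin{cor}\label{criterion}
Suppose that for every $\gamma\neq e$ and $\eta>0$ there is an $\eta$-thin family such that $\mu(\{x:\gamma\in H_x\})<\eta$ for all $\mu$. Then $(X,\Gamma)$ has the (URP).
\end{cor}
\begin{proof}
Given $(K,\delta)$ and $\eps$, take $\Lambda$ and $\eta$ from Theorem \ref{castles}. Concatenate the families for the elements $\gamma\in\Lambda\setminus\{e\}$, each with tolerance $\min\{\eps,\eta\}/\abs\Lambda$. The theorem applies with $Q=X$. By Lemma \ref{usc}(2), the complement of the castle has orbit capacity at most $6\eps$.
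\end{proof}

A group is \emph{allosteric} \cite{Jos} if it has a minimal, topologically free action on a compact space which is not essentially free for some ergodic invariant probability measure.

\begin{cor}
Every free minimal action of a countably infinite amenable group which is not allosteric has the (URP).
\end{cor}
\begin{proof}
Fix $\gamma\neq e$, $\eta>0$ and $x_0\in X$. By freeness, there are continuous functions $g_m$ with $g_m(x_0)=1$, whose supports shrink to $x_0$ and have measure at most $2^{-m}\eta$ for all $\mu$. The factor generated by all the $g_m$ is minimal, and the image of $x_0$ has trivial stabilizer. This factor is therefore topologically free. By hypothesis and ergodic decomposition, its set of $\gamma$-fixed points is null for every invariant measure. By Lemma \ref{usc}(1), the family $(g_1,\dots,g_m)$ satisfies the condition of Corollary \ref{criterion} for large $m$.
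\end{proof}

\begin{rem}
For a general amenable group, Section \ref{sec-words} removes symmetries only where an orbit is correlated with the chosen word. This suffices for the lower bound. The proof of the upper bound in \cite{Niu22} needs towers along all orbits, and it is not decided here whether these always exist.
\end{rem}

\end{document}
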